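\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

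\begin{document}

\title{Polynomial Gelfand--Zeitlin systems for coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the argument shift system of Mishchenko and Fomenko is a substitute for the Gelfand--Zeitlin system in every compact Lie algebra. First, all its fibers are connected, each of them meets a real flag manifold, and its image is the set of hyperbolic curves of the Weyl group. This extends the Lax conjecture (the Helton--Vinnikov theorem) to all Lie types. Second, on a regular coadjoint orbit the system has real analytic action-angle coordinates on a connected open subset of full measure. Its action variables are Lusztig's parameters for the canonical basis: they fill the Lusztig polytope of the orbit up to a null set.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fg$ be a compact simple Lie algebra of rank $r$ with $N$ positive roots. An invariant inner product identifies its coadjoint orbits with the adjoint orbits in $\fu=i\fg$. Let $\sigma$ be a Weyl involution of $\fg^\C$ preserving $\fu$, let $\fs\subset\fu$ be its fixed point set, and let $\fa\subset\fs$ be a maximal abelian subspace, with Weyl group $W$ and open chamber $C$. For $\mathfrak{su}(n)$ the spaces $\fu$, $\fs$ and $\fa$ consist of the traceless Hermitian, real symmetric and real diagonal matrices. An orbit $(X,\omega)$ meets $\fs$ in a Lagrangian submanifold $L$, the manifold of real flags.

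The unitary and orthogonal orbits carry the Gelfand--Zeitlin system of Guillemin and Sternberg \cite{GS}. Its fibers are connected and are cut out by explicit polynomials. It has action-angle coordinates on an open dense set, and the actions fill a polytope whose lattice points label a basis of the corresponding representation. The construction needs a multiplicity free chain of subalgebras, which the symplectic and exceptional algebras lack.

Every $\fg$ does have a polynomial integrable system, due to Mishchenko and Fomenko \cite{MF}. Let $\chi=(P_1,\dots,P_r):\fu\to\R^r$ be given by basic invariant polynomials, of degrees $d_1,\dots,d_r$. For $a\in\fa$ let $\cA_a$ be the affine space of polynomial curves $c:\R\to\R^r$ with $c_j(t)=P_j(a)t^{d_j}+(\text{lower order terms})$. Its dimension is $N+r$. The components of the \emph{argument shift map}
\[F_a:\fu\to\cA_a,\qquad F_a(x)(t)=\chi(x+ta),\]
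Poisson commute. We call $c$ \emph{hyperbolic} if $c(\R)\subset\chi(\fa)$, and we write $\cH_a\subset\cA_a$ for the set of hyperbolic curves.

Our first theorem describes the image and the fibers of this map.

\begin{theorem}\label{thm:image}
For every $a\in\fa$,
\begin{equation}\label{eq:lax}
F_a(\fu)=F_a(\fs)=\cH_a.
\end{equation}
If $a$ is regular, then moreover
\begin{itemize}
\item every fiber of $F_a:\fu\to\cH_a$ is connected;
\item the critical values in the interior of $\cH_a$ have codimension at least two;
\item every regular fiber is a Lagrangian torus in its orbit, and it meets $L$ in $2^N$ points.
\end{itemize}
\end{theorem}

For $\mathfrak{su}(n)$, the equality (\ref{eq:lax}) is the conjecture of Lax on determinantal representations of hyperbolic plane curves, which follows from the theorem of Helton and Vinnikov \cite{HV,LPR}.

The second theorem computes the action variables. A reduced word $\bi=(i_1,\dots,i_N)$ for the longest element of $W$ orders the positive roots as $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. It also parameterizes the canonical basis by tuples $n=(n_\alpha)_{\alpha>0}$ of non-negative integers \cite{Lu}. Two parameterizations differ by a piecewise linear bijection $R_\bi^\bj$ of $\R_{\geq0}^N$, and these bijections are compatible with composition. In the simply laced case, exchanging two orthogonal roots does not change $n$, and reversing a triple $\alpha,\alpha+\beta,\beta$ changes three coordinates:
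\begin{equation}\label{eq:move}
n'_{\alpha+\beta}=\min(n_\alpha,n_\beta),\qquad n'_\gamma+n'_{\alpha+\beta}=n_\gamma+n_{\alpha+\beta}\quad(\gamma=\alpha,\beta).
\end{equation}
The $\alpha_i$-coordinate of $R_\bi^\bj(n)$ is the same for all words $\bj$ which start with $i$, and we call it $\varepsilon_i(n)$. For $\lambda\in C$ put $\lambda_i=\ip{\lambda}{\alpha_i^\vee}$. The \emph{Lusztig polytope} is
\[\Delta_\bi(\lambda)=\{n\in\R^N_{\geq0}\mid \varepsilon_i(n)\leq\lambda_i\text{ for all }i\}.\]
It is a convex polytope. For integral $\lambda$ its lattice points label the canonical basis of the irreducible representation of highest weight $\lambda$ \cite{Lu,BZ}.

\begin{theorem}\label{thm:actions}
Let $(X,\omega)$ be the orbit of $\lambda\in C$. Let $a\in C$ be such that the ratios $\ip{\alpha}{\lambda}/\ip{\alpha}{a}$, $\alpha>0$, are distinct, and let $\bi$ be the reduced word which lists them in increasing order. There is a real analytic diffeomorphism
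\begin{equation}\label{eq:chart}
(n,\phi):(X^\circ,\omega,\sigma)\to\Big(U\times\T^N,\ \sum_{\alpha>0} dn_\alpha\wedge d\phi_\alpha,\ \iota\Big),
\end{equation}
where
\begin{itemize}
\item $X^\circ\subset X$ is open, connected and of full measure;
\item the tori $\{n\}\times\T^N$ are fibers of $F_a$;
\item $U$ is an open subset of $\Delta_\bi(\lambda)$ of full measure, star-shaped about the origin;
\item $\iota(n,\phi)=(n,-\phi)$, so that $L$ is given by $2\phi=0$;
\item the orthogonal projection of $x\in X^\circ$ to $\fa$ is $\lambda-\sum n_\alpha\alpha$.
\end{itemize}
Near $x=\lambda$ the action variables are
\begin{equation}\label{eq:actions}
n_\alpha(x)=-\frac{1}{4\pi i}\oint\ip{\mu(t)}{\alpha^\vee}\frac{dt}{t},
\end{equation}
where the contour is a small circle around $t_\alpha=-\ip{\alpha}{\lambda}/\ip{\alpha}{a}$, and $\mu(t)\in\fa^\C$ is the conjugate of $x+ta$ which is close to $\lambda+ta$.
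\end{theorem}

No integrality of $\lambda$ is required. Once $a$ is fixed, the only choice in (\ref{eq:chart}) is that of one among the $2^N$ sheets of $L$ as the origin of the angles.

Our starting point was the paper of Mart\'inez Torres \cite{MT}, who identifies an open dense subset of $X$, real analytically, with a star-shaped domain in $T^*L$. He asks how this picture relates to integrable systems and to large toric charts. Theorems \ref{thm:image} and \ref{thm:actions} provide, in every Lie type, an integrable system and a real analytic toric chart adapted to $L$. They should be compared with three lines of earlier work.
\begin{itemize}
\item Toric charts in all types were constructed by Harada and Kaveh for integral orbits \cite{HK}, by Alekseev, Hoffman, Lane and Li up to an arbitrarily small volume \cite{AHLL}, and by Hoffman and Lane for all orbits \cite{HL}. They come from gradient-Hamiltonian or Moser flows, and there are no equations for their tori. Here the tori are level sets of polynomials and the actions are abelian integrals.
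\item The singularities of $F_a$, and the connectedness of its \emph{regular} fibers, were studied by Brailov \cite{Br} and by Bolsinov and Oshemkov \cite{BO}. We reprove what we need. We do not know of an earlier description of the image for all types, or of the range of the action variables.
\item The quantum argument shift algebra has simple spectrum in every irreducible representation \cite{FFR}, and Halacheva, Kamnitzer, Rybnikov and Weekes showed that its eigenlines form the crystal of the representation \cite{HKRW}. Theorem \ref{thm:actions} is a classical counterpart of that result, with an independent proof. In type A, hyperbolic curves were related to polyhedral inequalities by Speyer \cite{Sp} and, through periods and Stokes matrices, by Alekseev, Neitzke, Xu and Zhou \cite{ANXZ}.
\end{itemize}

The proof of Theorem \ref{thm:image} is a continuity argument, as is the approach to plane curves in \cite{LP}. It rests on a version for Weyl groups of Nuij's smoothing of hyperbolic polynomials \cite{Nu}. For Theorem \ref{thm:actions} we vary $\lambda$ and $a$ while keeping the actions of a Liouville torus constant; deformations of this kind are familiar in soliton theory \cite{GrS}. We show that almost every torus survives as long as $\lambda$ increases. After rescaling, this brings the torus close to the highest weight, where (\ref{eq:move}) appears as a wall-crossing formula.

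In two respects Theorem \ref{thm:actions} gives less than \cite{GS,HL}. It is restricted to regular orbits, and we do not prove that the actions extend continuously to $X$. The difficulty with the second point is that $F_a$ has singular fibers over the interior of its image (Example \ref{ex:su3}). We expect that the actions do extend, to a homeomorphism from $F_a(X)$ onto $\Delta_\bi(\lambda)$.

The paper is organized as follows. Section \ref{sec:curves} studies hyperbolic curves and the critical points of $F_a$. Section \ref{sec:image} describes the system near the highest weight and proves Theorem \ref{thm:image}. Section \ref{sec:periods} introduces the isoperiodic deformations and proves Theorem \ref{thm:actions}. The existence of these deformations is the most technical step, and it is proved in the Appendix.

\section{Hyperbolic curves, singular times, and local circle actions}\label{sec:curves}

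We extend the inner product $\ip{\cdot}{\cdot}$ of $\fu$ bilinearly to $\fg^\C$, and we take $P_1(x)=\ip{x}{x}$. The conjugation of $\fg^\C$ which fixes $\fu$ is written $y\mapsto y^*$. Roots are regarded as vectors in $\fa$. The form $\omega$ is normalized so that the Hamiltonian vector field of $f$ is $2\pi i[\nabla f(x),x]$. Then the root sphere through $\lambda$ of a positive root $\alpha$ has area $\ip{\lambda}{\alpha^\vee}$. Circle actions have period one.

Let $\varpi=\prod_{\alpha>0}\ip{\alpha}{\cdot}$. The discriminant is the square-free polynomial $\cD$ such that $\cD\circ\chi=\varpi^2$ on $\fa$. A curve is \emph{strictly hyperbolic} if $c(\R)\subset\chi(C)$. Unless we say otherwise, $a$ belongs to $C$.

\begin{lemma}\label{lem:flow}
The set $\cH_a$ is closed and connected. Its interior is the set $\cH_a^\circ$ of strictly hyperbolic curves. This set is dense in $\cH_a$, and its intersection with any connected open subset of $\cH_a$ is connected.
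\end{lemma}

\begin{proof}
Consider on $C$ the vector field $\nabla\log\varpi=\sum_{\alpha>0}\alpha/\ip{\alpha}{\mu}$. It defines a derivation of $\R[\fa]^W$ which lowers degrees by two. Hence it induces a flow $\Phi_\tau$ on $\R^r$ which is polynomial and weighted homogeneous, with $\tau$ of weight two.

Pairing with a unit vector in $C$ gives $|\nabla\log\varpi|\geq\kappa\varpi^{-1/N}$ for some $\kappa>0$. Along a trajectory in $C$ we therefore have
\[\frac{d}{d\tau}\varpi^{2/N}\geq\frac{2\kappa^2}{N},\qquad \frac{d}{d\tau}|\mu|^2=2N.\]
So trajectories stay in $C$ for all positive time. The first bound is uniform, and by continuity $\Phi_\tau(\chi(\fa))\subset\chi(C)$ for $\tau>0$.

Applied pointwise to curves, $\Phi_\tau$ is a flow on $\cA_a$ which sends $\cH_a$ into $\cH^\circ_a$ for $\tau>0$. The set $\cH_a^\circ$ is open because $a$ is regular. It is thus dense in the closed set $\cH_a$, and it contains any interior point $c=\Phi_\tau(\Phi_{-\tau}c)$. Since $\cH_a$ is semialgebraic, its connected open subsets are path connected, and $\Phi_\tau$ pushes a path into $\cH_a^\circ$ for small $\tau$. Finally, the rescaling
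\begin{equation}\label{eq:scaling}
c_j(t)\mapsto s^{d_j}c_j(t/s),\qquad s>0,
\end{equation}
which corresponds to $x\mapsto sx$, contracts $\cH_a$ to the curve $\chi(ta)$ as $s\to0$.
\end{proof}

For $x\in\fu$ put $v_j(t)=\nabla P_j(x+ta)$. By Kostant's criterion \cite{Ko}, the polynomial $v_1\wedge\dots\wedge v_r$ has degree $N$, and it vanishes at $t\in\C$ exactly when $x+ta$ is not a regular element of $\fg^\C$. We call its zeros the \emph{singular times} of $(x,a)$, and we let $m=m(x,a)$ be their number, counted with multiplicity. Non-real singular times come in conjugate pairs. For real $t$ and $c=F_a(x)$,
\begin{equation}\label{eq:real-times}
|v_1\wedge\dots\wedge v_r|^2(t)=\mathrm{const}\cdot\cD(c(t)),
\end{equation}
because the Jacobian of $\chi|_\fa$ is a multiple of $\varpi$. So the real singular times and their multiplicities depend only on $c$. The next lemma is well known (cf.\ \cite{BO}).

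\begin{lemma}\label{lem:rank}
The rank of $dF_a$ at $x$ is $N+r-m$. If $x$ is regular, the rank of the restriction to its orbit is $N-m$.
\end{lemma}

\begin{proof}
The gradients of the components of $F_a$ are the coefficients of the $v_j$. They span the sum of the kernels of $\mathrm{ad}_x+t\,\mathrm{ad}_a$ for generic $t$. The same space is spanned by the coefficients of a minimal polynomial basis $v'_1,\dots,v'_r$ of the kernel of this pencil, and these coefficients are linearly independent by Kronecker's normal form \cite[Chapter XII]{Ga}. The wedge product of the $v'_j$ has no zeros and has degree $\sum\deg v_j'$. Thus $\sum\deg v'_j=N-m$, and there are $N-m+r$ coefficients. For the last claim, the components $P_j(x)$ of $F_a$ are independent equations for a regular orbit.
\end{proof}

Next we produce periodic flows, using the factorization method of \cite{RS}. Let $D\subset\C\setminus\{0\}$ be a closed disk. Suppose that on $D$ we can write
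\begin{equation}\label{eq:diagonal}
x_0+ta_0=\Ad_{g(t)}\mu(t),\qquad g(t)\in\mathrm{G}^\C,\quad\mu(t)\in\fa^\C,
\end{equation}
with $g$ and $\mu$ holomorphic and $\mu$ regular on $\partial D$. Every curve $c$ close to $F_{a_0}(x_0)$ has a unique nearby lift $\mu:\partial D\to\fa^\C$. For a coroot $h$ we define
\[K_h(c)=\frac{1}{2\pi i}\oint_{\partial D}\ip{\mu(t)}{h}\frac{dt}{t}.\]
We use the same name for a function of $c$ and for its composition with $F_a$. All such functions Poisson commute.

\begin{lemma}\label{lem:circle}
For $a=a_0$, the function $K_h$ and its gradient vanish at $x_0$. For $a$ close to $a_0$, its Hamiltonian flow on $\fg^\C$ has period one near $x_0$.
\end{lemma}

\begin{proof}
For $(x,a)$ close to $(x_0,a_0)$ we continue (\ref{eq:diagonal}) along $\partial D$ and set $H(t)=\Ad_{g(t)}h$. First order perturbation theory gives $\nabla K_h=\frac{1}{2\pi i}\oint H\,dt/t$. The first claim follows from Cauchy's theorem.

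For $s\in[0,1]$ the loop $\exp(2\pi i sH)$ is close to one which extends holomorphically to $D$. Hence it factors uniquely as $g_-^{-1}g_+$, where $g_+$ is holomorphic inside $D$, and $g_-$ is holomorphic outside $D$, close to $1$, and equal to $1$ at infinity. Since $H(t)$ commutes with $x+ta$, we have $\Ad_{g_-}(x+ta)=\Ad_{g_+}(x+ta)$ on $\partial D$. This function of $t$ is entire and equals $ta+O(1)$, so it has the form $x_s+ta$. Differentiating the factorization in $s$ gives
\[\dot g_+g_+^{-1}-\dot g_-g_-^{-1}=2\pi i\,\Ad_{g_-}H.\]
We integrate against $dt/(2\pi it)$ and obtain $(\dot g_-g_-^{-1})|_{t=0}=2\pi i\nabla K_h(x_s)$. Thus $x_s$ is the Hamiltonian trajectory of $x$. At $s=1$ the loop is trivial, so $x_1=x$.
\end{proof}

Let $t_0$ be a singular time of $(x_0,a_0)$ such that $y=x_0+t_0a_0$ is semisimple, and let $\fl$ be the centralizer of $y$. For $(x,a,t)$ near $(x_0,a_0,t_0)$ we can conjugate $x+ta$ holomorphically into $\fl$, and to first order this is the orthogonal projection. Let $w(x,a,t)$ be the component of the result in $[\fl,\fl]$. Then
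\begin{equation}\label{eq:levi}
w(x_0,a_0,t)=(t-t_0)\big(a'+O(t-t_0)\big),
\end{equation}
where $a'$ is the projection of $a_0$ to $[\fl,\fl]$. We say that $t_0$ is \emph{nodal} if $[\fl,\fl]$ is a sum of copies of $\mathfrak{sl}(2,\C)$ and $a'$ is regular semisimple in it. Each copy $\fm$ is then called a \emph{node}.

If $t_0$ is real, then $y$ is always semisimple. By (\ref{eq:real-times}) and (\ref{eq:levi}), the multiplicity of $t_0$ is at least the number of positive roots of $\fl$, with equality exactly when $a'$ is regular. Therefore the curve determines whether a real singular time is nodal, and a real singular time of multiplicity one is nodal. Conjugating $y$ into $\overline C$ takes a real node to the subalgebra of a simple root $\alpha_i$. We call $i$ the \emph{type} of the node.

Assume that $x_0\in\fu$ is regular, so that $t_0\neq0$. At a nodal time, (\ref{eq:levi}) shows that (\ref{eq:diagonal}) holds on a small disk around $t_0$. To a node $\fm$ with coroot $h$ we attach the function $J=\frac12K_h$. Here we identify $h$ with $\Ad_{g(t_0)}h\in\fm$. If $t_0$ is real, we choose the sign of $h$ so that $t_0\ip{a_0}{h}>0$.

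\begin{proposition}\label{pro:nodes}
The following holds near $(x_0,a_0)$.
\begin{enumerate}[(i)]
\item If $t_0$ is real, then $J$ is real and non-negative, and it generates a circle action. Its fixed point set is $\{J=0\}$, and this is the locus where the node persists. In each orbit this set has codimension two, and its normal plane is rotated once. The normal planes of different nodes are symplectically orthogonal.
\item If $t_0$ is not real, then $4\Re J$ generates a non-trivial circle action. In each nearby orbit this action has a fixed point at which $J=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Complete $h$ to a standard basis $e,h,f$ of $\fm$, with $f=e^*$ if $t_0$ is real. Let $w_e,w_h,w_f$ be the pairings of $w$ with these vectors. After a conjugation depending on $t$, both $w_e$ and $w_f$ vanish identically at $(x_0,a_0)$. Since $\ip{\mu}{h}^2=w_h^2+4w_ew_f$, we can expand the square root and take the residue at $t_0$:
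\begin{equation}\label{eq:hessian}
J(x_0+\xi)=\frac{\ip{\xi}{e}\ip{\xi}{f}}{t_0\ip{a_0}{h}}+O(|\xi|^3).
\end{equation}
We have $\ip{x_0}{[e,f]}=-t_0\ip{a_0}{h}\neq0$. So the linearized flow multiplies $\ip{\xi}{e}$ and $\ip{\xi}{f}$ by $\exp(\mp2\pi is)$, and it fixes their common kernel. For any other node $\fm'$,
\begin{equation}\label{eq:orthogonal}
\ip{x_0}{[\fm,\fm']}=0.
\end{equation}
Indeed, nodes at the same time commute. If the times differ, then $x_0$ is a linear combination of two elements which commute with $\fm$ and with $\fm'$, respectively.

The node persists exactly when $w_e=w_f=0$ at the zero of $t\mapsto w_h$. On this locus $J$ and $\nabla J$ vanish, by Lemma \ref{lem:circle}.

If $t_0$ is real, then $\mu(\bar t)=\overline{\mu(t)}$, so $J$ is real. By Lemma \ref{lem:circle} its time one map is an involution. It is tangent to the identity at $x_0$, and hence it is the identity. The locus where the node persists has codimension two and is transverse to the orbits, so it is the whole fixed point set. Now (\ref{eq:hessian}) and (\ref{eq:orthogonal}) give (i).

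If $t_0$ is not real, then $\overline{J(x^*)}$ is the function attached to the node $\fm^*$ at $\bar t_0$. So $4\Re J$ is the sum of two commuting Hamiltonians of period one. By (\ref{eq:orthogonal}), the covectors $e,f,e^*,f^*$ are independent along the orbit. Hence the Hessian of $\Re J$ does not vanish, and the locus where the node persists is transverse to the orbits. This gives (ii).
\end{proof}

\section{The highest weight, the image, and the fibers}\label{sec:image}

The singular times of a pair $(\lambda,a)\in C\times C$ are the negative numbers $t_\alpha$ of Theorem \ref{thm:actions}. We call the pair \emph{admissible} if positive roots with the same time are orthogonal. In that case there is one node for each positive root $\alpha$, and the function attached to it is the function $n_\alpha$ in (\ref{eq:actions}). We write $x_\fa$ for the orthogonal projection of $x$ to $\fa$.

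\begin{lemma}\label{lem:vertex}
Let $(\lambda,a)$ be admissible and let $X$ be the orbit of $\lambda$. In a Darboux chart of $X$ centered at $\lambda$, the map $n=(n_\alpha)$ is the momentum map of the standard action of $\T^N$ on $\C^N$. The orbits of this action near $\lambda$ are fibers of $F_a$, and
\begin{equation}\label{eq:weight}
x_\fa=\lambda-\sum_{\alpha>0}n_\alpha\alpha.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{pro:nodes} and the equivariant Darboux theorem. The coefficient of $t^{d_j-1}$ in $P_j(x+ta)$ is $\ip{\nabla P_j(a)}{x}$. Thus $F_a(x)$ determines both $x_\fa$ and $|x|$. In particular $F_a$ is proper, its fiber through $\lambda$ is a point, and the nearby fibers in $X$ lie in the chart. They are orbits, because $F_a$ is invariant and $n$ factors through it.

Let $D$ be a disk which does not contain $0$ and has no $t_\alpha$ on its boundary. For $x$ near $\lambda$ we can split $\partial D$ into small circles around the singular times. Inside each circle, the component of $\mu$ orthogonal to the roots which vanish there extends holomorphically. Hence
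\begin{equation}\label{eq:split}
K_h=-\sum_{t_\alpha\in D}\ip{\alpha}{h}\,n_\alpha.
\end{equation}
If $D$ contains all the $t_\alpha$, then the residues at $0$ and $\infty$ give $K_h=\ip{x_\fa-\lambda}{h}$. This proves (\ref{eq:weight}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:image}]
We may assume that $a\in\overline C$. Every element of $\fu$ is conjugate to one of $\fa$, so $F_a(\fu)\subset\cH_a$.

Suppose first that $a\in C$. A critical point over $\cH_a^\circ$ has no real singular time, so it has $m\geq2$. By Lemma \ref{lem:rank} and the semialgebraic Sard theorem, the critical values in $\cH_a^\circ$ form a closed subset of codimension at least two. Let $\cR_a$ be its complement in $\cH_a^\circ$. By Lemma \ref{lem:flow}, the set $\cR_a$ is connected and dense in $\cH_a$.

Over $\cR_a$ the map $F_a$ is a proper submersion, so all its fibers there are diffeomorphic. Choose $\lambda$ such that $(\lambda,a)$ is admissible. Lemma \ref{lem:vertex} exhibits fibers which are free $\T^N$-orbits. They have $m=0$, so they lie over $\cR_a$. Hence every fiber over $\cR_a$ is a single Lagrangian torus.

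The involution $\sigma$ preserves $F_a$ and reverses the Hamiltonian vector fields of its components. On each of these tori it therefore has the form $\phi\mapsto\mathrm{const}-\phi$, with $2^N$ fixed points. So the closed set $F_a(\fs)$ contains $\cR_a$, and (\ref{eq:lax}) follows.

Suppose that the fiber over $c\in\cH_a$ is covered by two disjoint open sets $V_1,V_2\subset\fu$, both of which meet it. By properness, $c$ has a connected open neighborhood $O\subset\cH_a$ whose preimage lies in $V_1\cup V_2$. By Lemma \ref{lem:flow} the set $O\cap\cR_a$ is connected. Then its preimage is connected as well, so it misses one of the $V_k$. This is impossible, because $F_a$ is a dominant polynomial map and hence $F_a^{-1}(\cR_a)$ is dense in $\fu$.

Finally, let $a\in\overline C$ and $c\in\cH_a$. For $\epsilon>0$, the curve $c_\epsilon(t)=\Phi_{\epsilon(1+t^2)}(c(t))$ belongs to $\cH_{a_\epsilon}$, where $a_\epsilon\in C$ is defined by $\chi(a_\epsilon)=\Phi_\epsilon(\chi(a))$. Write $c_\epsilon=F_{a_\epsilon}(x_\epsilon)$ with $x_\epsilon\in\fs$. The points $x_\epsilon$ stay bounded as $\epsilon\to0$, and any limit point $x$ satisfies $F_a(x)=c$.
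\end{proof}

\begin{example}
For $\fg_2$ we can choose the invariant of degree six so that $\chi(\fa)=\{|P_2|\leq P_1^3\}$. Theorem \ref{thm:image} says that real polynomials $c_1,c_2$ of degrees at most $2$ and $6$ are the invariants of a line $x+ta$ in $\fs$ if and only if $|c_2|\leq c_1^3$ on $\R$.

In general, the curves $\chi(x+ta)$ depend only on the reflection group $W$. For instance, they are the same for $\mathfrak{so}(2n+1)$ and $\mathfrak{sp}(n)$. Evaluating at $t=0,1,\infty$ recovers the corresponding fact for the orbits of $x$, $x+a$ and $a$, which is due to Kapovich, Leeb and Millson \cite{KLM}.
\end{example}

\section{Isoperiodic deformations}\label{sec:periods}

Let $\cB$ be the set of curves $c\in\cH_a$, for all $a\in C$, such that $c(0)=\chi(\lambda)$ with $\lambda\in C$. The map
\[p:\cB\to C\times C,\qquad c\mapsto(\lambda,a),\]
is proper. Let $\cR\subset\cB$ be the union of the sets $\cR_a$. It is a connected manifold of dimension $N+2r$, and we think of its points as Liouville tori. We denote by $\cR_{p_0}$ its fiber over $p_0\in C\times C$.

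Let $x$ lie in the orbit $X$ of $\lambda$. When $t\geq0$ and $x+ta$ is regular, let $f_t(x)$ be the point of $X$ in the Weyl chamber which contains $x+ta$. Then $f_0(x)=x$ and $f_\infty(x)=\lambda$. So a loop $\gamma$ in a Liouville torus bounds the disk swept out by $f_t(\gamma)$, $t\in[0,\infty]$. The symplectic area of this disk is a locally defined real analytic function on $\cR$, which we call a \emph{period}.

The periods form a local system of lattices of rank $N$. By the Liouville--Arnold theorem, a basis $I=(I_1,\dots,I_N)$ gives local coordinates $(I,p)$ on $\cR$, and $|dI_1\cdots dI_N|$ is the push-forward of the Liouville measure of $X$. The rescaling (\ref{eq:scaling}) multiplies periods by $s$.

We first describe the periods at the simplest singular fibers. We call $c\in\cB$ a \emph{corner of order} $k\geq1$ if its real singular times are nodal, with $k$ nodes in total, and no point of its fiber has other singular times.

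\begin{proposition}\label{pro:corner}
Let $c$ be a corner whose nodes have times $t_1,\dots,t_k$, types $i_1,\dots,i_k$, and functions $J_1,\dots,J_k$. Near $c$, the set $\cB$ is the manifold with corners $\{J_1,\dots,J_k\geq0\}$, with interior $\cR$. It has a smooth chart $(I,p)$, where $I$ is a basis of periods such that, for $l\leq k$,
\begin{equation}\label{eq:vanishing}
I_l=J_l\quad\text{if }t_l<0,\qquad\qquad I_l=\lambda_{i_l}-J_l\quad\text{if }t_l>0.
\end{equation}
\end{proposition}

\begin{proof}
Fix the orbit and the value of $a$. By Proposition \ref{pro:nodes}, the $J_l$ generate a $\T^k$-action which fixes the fiber and rotates $k$ orthogonal normal planes. By invariance, $dF_a$ vanishes on these planes. If a combination of the $dJ_l$ vanished at $c$, then the Hessian of the same combination of the $J_l\circ F_a$ would factor through $dF_a$, contradicting (\ref{eq:hessian}). So the $dJ_l$ are independent. By Lemma \ref{lem:rank} their common kernel is the image of $dF_a$.

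Since the fiber is connected, it is a single compact orbit of the system, non-degenerate and of elliptic type. We apply the normal form theorem for such orbits \cite{El,MZ}, carrying $p$ along as a parameter. It shows that $\cB$ has the stated form, and that the $J_l$ can be completed to smooth action variables. These differ from periods by smooth functions of $p$.

It remains to compute the period of an orbit of $J_l$ in a regular torus. In the normal form this orbit bounds a small disk $\delta$ of area $J_l$, and only the center $x$ of $\delta$ has a singular time. If $t_l<0$, then $f_t$ is defined on $\delta\times[0,\infty]$, and the period is $J_l$ by Stokes' theorem.

If $t_l>0$, then $f_t$ is undefined at one point of $\delta\times[0,\infty]$. Near that point, $w$ is a local diffeomorphism onto a neighborhood of $0$ in $\fm\cap\fu\cong\R^3$. So a small sphere around the point is mapped to a sphere homotopic, up to sign, to the root sphere of $\alpha_{i_l}$. Hence the period is $J_l\pm\lambda_{i_l}$. The orientation of $\delta$ is determined by the sign of $\ip{x}{h}$, and the direction of $\partial_tw$ by the sign of $\ip{a}{h}$. These signs are opposite because the singular time is positive. So the sign in front of $\lambda_{i_l}$ is universal, and we can read it in $\mathfrak{su}(2)$. There $\delta$ is a cap around $-\lambda$, and the swept disk is the complementary cap. Reversing the orientation of the loop gives (\ref{eq:vanishing}).
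\end{proof}

In particular, the $n_\alpha$ form a basis of periods near the highest weight. Let $\rho^\vee$ be half the sum of the positive coroots. By (\ref{eq:weight}) and analytic continuation, the \emph{depth} $\eta=\ip{\lambda-x}{\rho^\vee}$ is a period on all of $\cR$. By Kostant's convexity theorem, $\lambda-x_\fa$ is a non-negative combination of simple roots. Hence
\begin{equation}\label{eq:depth}
|x-\lambda|^2=2\ip{\lambda-x}{\lambda}\leq\mathrm{const}\cdot|\lambda|\,\eta.
\end{equation}

An \emph{isoperiodic lift} of a map into $C\times C$ is a continuous lift to $\cR$ along which the periods are constant. Since $(I,p)$ are local coordinates, such lifts exist locally and are determined by one point. Globally, they may run into singular fibers. We call a segment $p_u=(\lambda^u,a^u)$, $u\in[0,1]$, \emph{ascending} if $\lambda^1-\lambda^0\in C$. The following result is proved in the Appendix.

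\begin{proposition}\label{pro:lift}
There is a proper algebraic subset $\Theta\subset\fa\times\fa$ such that the following holds for every ascending segment $p_u$ in $C\times C$ and almost every $c\in\cR_{p_0}$.
\begin{enumerate}[(i)]
\item The segment has an isoperiodic lift which starts at $c$.
\item If $p_0\notin\Theta$, then the map $(s,u)\mapsto(s\lambda^u,a^u)$, defined on $[1,\infty)\times[0,1]$, has an isoperiodic lift with value $c$ at $(1,0)$.
\end{enumerate}
\end{proposition}

Near the highest weight we can compute these lifts. Each plane spanned by roots $\alpha,\beta$ defines a \emph{wall} $\{t_\alpha=t_\beta\}$ in $C\times C$, and different planes define different walls. Off the walls, the line $\lambda+ta$ goes from $C$ to $-C$ as $t$ decreases from $0$, crossing one root hyperplane at a time. The types of the successive nodes are the letters of the reduced word attached to $(\lambda,a)$ in Theorem \ref{thm:actions}.

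\begin{lemma}\label{lem:wall}
Let $\fg$ be simply laced. Let $p_u$ be a segment which crosses the walls transversely and one at a time, and whose endpoints have reduced words $\bi$ and $\bj$. Let $n\in\R^N_{>0}$ be small and lie outside a certain finite union of linear hyperplanes. Then the segment has an isoperiodic lift from the torus of Lemma \ref{lem:vertex} with actions $n$ over $p_0$ to the one with actions $R_\bi^\bj(n)$ over $p_1$.
\end{lemma}

\begin{proof}
The depth is constant along a lift, so by (\ref{eq:depth}) the lift stays close to the highest weight. As long as $p_u$ is admissible, the $n_\alpha$ are periods and they remain constant. So we only need to treat a short segment across a wall on which $t_\alpha=t_{\alpha+\beta}=t_\beta$.

Take a disk which contains these three times and no others. Lemma \ref{lem:circle} applies at $x_0=\lambda$ to $h=\alpha^\vee$ and $h=\beta^\vee$. By (\ref{eq:split}), the $N-1$ functions
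\[q_1=n_\alpha+n_{\alpha+\beta},\qquad q_2=n_\beta+n_{\alpha+\beta},\qquad n_\gamma\quad(\gamma\neq\alpha,\beta,\alpha+\beta)\]
extend to an analytic map $q$, defined on a neighborhood of the highest weight which is uniform along the segment. After a rational change of basis, $q$ is the momentum map of a torus action which fixes $\lambda$. As $f_t$ is defined near $\lambda$, the components of $q$ are rational combinations of periods. The weights of the action at $\lambda$ do not depend on $u$. By the equivariant Darboux theorem, $q$ is therefore a submersion on the orbit wherever all its components are positive and $q_1\neq q_2$.

Fix a small value of $q$ of this kind, and let $S\subset\cB$ be its level set over the segment. It is compact, because the depth is a function of $q$. By Lemma \ref{lem:rank} we have $m\leq1$ over $S$. So $S$ consists of regular points and of corners of order one with negative time. At such a corner the period $J$ is independent of the components of $q$, since its differential on the orbit vanishes. Proposition \ref{pro:corner} now shows that $S$ is a compact surface with boundary, and that the curves on which the periods are constant foliate it, with the boundary components among the leaves.

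These leaves give an affine bijection between the fibers of $S$ over the two endpoints. By Lemma \ref{lem:vertex}, each of these fibers is the interval
\[0\leq n_{\alpha+\beta}\leq\min(q_1,q_2).\]
The three roots correspond to letters $iji$ on one side of the wall and $jij$ on the other. So on the first side the node at the end $n_{\alpha+\beta}=0$ has type $j$, and the node at the other end has type $i$. On the second side the types are exchanged. The type is constant along a boundary component of $S$, and hence the bijection reverses the interval:
\[n'_{\alpha+\beta}=\min(q_1,q_2)-n_{\alpha+\beta}=\min(n_\alpha,n_\beta).\]
This is (\ref{eq:move}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:actions}]
We allow $p_0=(\lambda,a)$ to be any admissible pair. The reduced words of nearby pairs differ by exchanges of orthogonal roots, so they define the same polytope.

\emph{The chart.} The Euler vector field $E=\sum I_k\,\partial/\partial I_k$ on $\cR_{p_0}$ does not depend on the basis of periods. Let $B^\circ$ be the set of points whose backward trajectory $c_{-\tau}$ exists for all $\tau\geq0$. The depth decays exponentially along such a trajectory. By (\ref{eq:depth}) the trajectory enters the chart of Lemma \ref{lem:vertex}, where $E=\sum n_\alpha\,\partial/\partial n_\alpha$. Hence $B^\circ$ is open, and the formula
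\[n(c)=\mathrm{e}^{\tau}\,n(c_{-\tau}),\qquad\tau\gg0,\]
extends $n$ to a basis of periods on $B^\circ$. This map is a real analytic diffeomorphism onto an open set $U\subset\R^N_{>0}$. The set $U$ is star-shaped and contains all small points of $\R_{>0}^N$, so it is contractible.

The backward flow for time $\tau$ is the isoperiodic lift of the segment from $(\lambda,a)$ to $(\mathrm{e}^\tau\lambda,a)$, followed by a rescaling. By Proposition \ref{pro:lift}(i), the set $X^\circ=F_a^{-1}(B^\circ)$ has full measure in $X$.

At a point of $L$ the differential of $F_a$ vanishes on the $(-1)$-eigenspace of $\sigma$. So $L\cap X^\circ\to U$ is a covering, which is trivial. We take one sheet as a Lagrangian section and flow it by the $n_\alpha$. This gives the action-angle coordinates (\ref{eq:chart}), in which $\sigma$ becomes $\iota$. Equation (\ref{eq:weight}) holds on $X^\circ$ by analytic continuation.

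\emph{The inclusion $U\subset\Delta_\bi(\lambda)$.} In this step we assume that $\fg$ is simply laced; the other types are treated in Section \ref{ssec:folding}. A point of $U$ stays in $U$ when $p_0$ is perturbed, and the inequalities to be proved are closed conditions. So we may assume that $p_0$ lies neither in $\Theta$ nor on a wall, and it is enough to prove them for almost every $c\in B^\circ$.

Fix $i$, and let $\nu$ be the sum of the fundamental weights other than the $i$-th one. For each large integer $M$, choose $p_1=(\lambda^1,a^1)$ within distance $1/M$ of $(\lambda+M\nu,a)$, so that the segment from $p_0$ to $p_1$ is ascending and is as in Lemma \ref{lem:wall}. The word $\bj$ of $p_1$ starts with $i$, because $t_{\alpha_i}$ is the only singular time which stays bounded as $M\to\infty$.

Take the lift of Proposition \ref{pro:lift}(ii), and let $c^1\in\cR_{p_1}$ be its value at $(1,1)$. Its edges $u=0$ and $u=1$ give, after rescaling, the backward trajectories of $c$ and $c^1$. Its restriction to a fixed large $s$, rescaled by $1/s$, is a lift of the segment which joins the tori with actions $n(c)/s$ and $n(c^1)/s$. For almost every $c$, Lemma \ref{lem:wall} gives $n(c^1)=R_\bi^\bj(n(c))$. In particular,
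\begin{equation}\label{eq:epsilon}
\varepsilon_i(n(c))=n_{\alpha_i}(c^1).
\end{equation}

Now we rescale $c^1$ and its backward trajectory by $1/M$. They then lie over the orbit of $\lambda'=\lambda^1/M$ and have depth $O(1/M)$. By (\ref{eq:depth}), all these curves tend to $\chi(\nu+ta)$ as $M\to\infty$. For curves near this limit we consider
\[K=\frac{1}{2\pi i}\oint\ip{\mu(t)}{\alpha_i^\vee}\frac{dt}{t},\]
where the contour is a fixed small circle around $0$. Near the highest weight $\lambda'$ we can split the contour into circles around $0$ and $t_{\alpha_i}$, and we find $K=\lambda'_i-2n_{\alpha_i}$. By analytic continuation this holds along the whole trajectory.

The function $\ip{\mu}{\alpha_i^\vee}^2$ extends holomorphically inside the circle. It has two zeros there and is non-negative on the real axis. So it equals $(t-\zeta)(t-\bar\zeta)\,b(t)^2$, where $b$ is close to the constant $\ip{a}{\alpha_i^\vee}$. At $t=0$ we get $\lambda_i'=|\zeta|\,b(0)$. On the circle we have $\ip{\mu}{\alpha_i^\vee}=(t-\Re\zeta)\,b(t)+O(|\zeta|^2)$, and so
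\[K=-b(0)\Re\zeta+O(|\zeta|^2)\geq-\lambda_i'-O(M^{-2}).\]
Undoing the rescaling, we obtain $n_{\alpha_i}(c^1)\leq\lambda_i+O(1/M)$. We let $M\to\infty$ in (\ref{eq:epsilon}) and conclude that $\varepsilon_i(n(c))\leq\lambda_i$.

\emph{The volume.} The volume of $U$ is the symplectic volume of $X$, which is $\prod_{\alpha>0}\ip{\lambda}{\alpha^\vee}/\ip{\rho}{\alpha^\vee}$, where $\rho$ is half the sum of the positive roots. By the count of lattice points and Weyl's dimension formula, this is also the volume of $\Delta_\bi(\lambda)$, first for rational $\lambda$ and then for all $\lambda$ by continuity. So $U$ has full measure in $\Delta_\bi(\lambda)$.
\end{proof}

\begin{example}\label{ex:su3}
For $\mathfrak{su}(3)$ and $\bi=(1,2,1)$, write $n_1,n_2,n_3$ for the coordinates of $\alpha_1,\alpha_1+\alpha_2,\alpha_2$. The Lusztig polytope is
\[n_1,n_2,n_3\geq0,\qquad n_1\leq\lambda_1,\qquad n_2\leq\lambda_2,\qquad n_2+n_3-n_1\leq\lambda_2.\]
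It is a unimodular copy of the Gelfand--Zeitlin polytope. However, the two fibrations are different. Let $\lambda=\mathrm{diag}(l_1,l_2,l_3)$ and $a=\mathrm{diag}(a_1,a_2,a_3)$, and let $x$ run over the root sphere of $\alpha_1+\alpha_2$ through $\lambda$. The middle entry $l_2+ta_2$ of $x+ta$ is an eigenvalue of the complementary block when
\[(a_1-a_2)(a_2-a_3)\,t^2+\ell(x)\,t+(l_1-l_2)(l_2-l_3)=0,\]
for an affine function $\ell$ which has opposite signs at the two poles of the sphere. Where $\ell$ is small, these singular times are not real. They give singular fibers over the interior of $F_a(X)$.
\end{example}

\subsection{Arbitrary root systems}\label{ssec:folding}

It remains to prove the inclusion $U\subset\Delta_\bi(\lambda)$ when $\fg$ is not simply laced. In this case $\fg$ is the fixed subalgebra of a diagram automorphism of an algebra $\tilde\fg$ of type $A_{2k-1}$, $D_k$ or $E_6$. We use a tilde for the objects attached to $\tilde\fg$, and we restrict its inner product to $\fg$.

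\begin{enumerate}
\item A root $\alpha$ of $\fg$ corresponds to an orbit $O_\alpha$ of mutually orthogonal roots of $\tilde\fg$, and $\alpha^\vee$ is the sum of their coroots. We have $C\subset\tilde C$, and a pair $(\lambda,a)$ with distinct ratios is admissible for $\tilde\fg$. Put
\begin{equation}\label{eq:unfold}
\tilde n_{\tilde\alpha}=n_\alpha/|O_\alpha|,\qquad\tilde\alpha\in O_\alpha.
\end{equation}
The maps $R_\bi^\bj$ of $\fg$ are the restrictions of those of $\tilde\fg$ under (\ref{eq:unfold}), so that $n\in\Delta_\bi(\lambda)$ if and only if $\tilde n\in\tilde\Delta(\lambda)$ (see \cite{BZ,Ka}).

\item The inclusion $\fa\subset\tilde\fa$ induces a map $\cB\to\tilde\cB$. By (\ref{eq:actions}), the two sets of actions are related by (\ref{eq:unfold}) near the highest weight.

\item If $c\in\cR$ and $\cD\circ c$ has simple zeros, then the image of $c$ lies in $\tilde\cR$. Indeed, at a zero $t_0$ a single positive root $\alpha$ vanishes, and $\ip{\mu}{\alpha}^2$ vanishes to first order. For any $\tilde x$ in the fiber, we conjugate $\tilde x+ta$ near $t_0$ into the Levi subalgebra with positive roots $O_\alpha$. Its component in each copy of $\mathfrak{sl}(2,\C)$ has a determinant with a simple zero, so the component does not vanish at $t_0$. Thus $\tilde x+t_0a$ is regular.

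\item By Lemma \ref{lem:simple} below, for almost every $(\lambda,a)$ the curves excluded in (3) have codimension at least two in $U$. So for almost every $n\in U$ the segment $\{sn\mid0<s\leq1\}$ is mapped into $\tilde\cR$. By (2) and analytic continuation, its image is a trajectory of $\tilde E$. Hence $\tilde n\in\tilde U\subset\tilde\Delta(\lambda)$.
\end{enumerate}
As in the simply laced case, the inclusion for almost all $(\lambda,a,n)$ implies it for all of them.

\section{Appendix: The domain of the isoperiodic lifts}

The idea of the proof of Proposition \ref{pro:lift} is the following. Along an ascending segment, a lift moves away from the corners whose nodes have positive times. At all other singular curves, the limits of the periods form a null set. We start with two dimension counts.

\begin{lemma}\label{lem:simple}
The curves $c\in\cR$ such that $\cD\circ c$ has a multiple zero form a subset of codimension at least two.
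\end{lemma}

\begin{proof}
The set $\cR$ is open in the vector space of real curves with $\deg c_j\leq d_j$. The 1-jets along which $\cD$ vanishes to second order form a subvariety $V\subset\C^{2r}$ of complex codimension two. It is invariant under the group of 1-jets of non-vanishing functions $b$, acting by $c_j\mapsto b^{d_j}c_j$.

Fix $t\notin\R$. As $d_1=2$ and $d_j\geq3$ for $j>1$, the jets of real curves at $t$ form a real hyperplane, defined by a condition on $c_1$. At the jet of any $c\in\cR$, the orbit of the group is transverse to this hyperplane. This is clear if $c_1(t)\neq0$. If $c_1(t)=0$, then $c_1'(t)\neq0$ is constrained to a real line, and the group rotates it. So the jet lies in $V$ on a set of real codimension four. Letting $t$ vary proves the lemma.
\end{proof}

We call $c\in\cB$ a \emph{focus curve} if it is strictly hyperbolic and some point of its fiber has a non-real node.

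\begin{lemma}\label{lem:strata}
\begin{enumerate}[(i)]
\item In each fiber of $p$, the curves which are neither in $\cR$ nor corners form a set of dimension at most $N-2$.
\item The set $Z'$ of curves which are not in $\cR$, not corners, and not focus curves has codimension at least three in $\cB$.
\item Near a focus curve $c$ there is a single-valued non-zero period which tends to $0$ at $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
A curve outside $\cR$ with $m\leq1$ on its fiber is a corner. So (i) follows from Lemma \ref{lem:rank} and Sard's theorem.

For (ii), the images of the points with $m\geq3$ have codimension at least three, for the same reason. A curve of $Z'$ with $m\leq2$ on its fiber is of one of two kinds.

In the first kind there is a real singular time at which $[\fl,\fl]=\mathfrak{sl}(2,\C)$ and $a'=0$. By Theorem \ref{thm:image} such a curve comes from a pair $(y-ta,a)\in\fs\times\fs$. That $y$ be singular is a condition of codimension two in $\fs$, and so is $a'=0$. As $t$ is free, these pairs have codimension at least three. The condition is invariant under conjugation, so the same bound holds in $\fs\times C$, which has the dimension of $\cB$.

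In the second kind the curve is strictly hyperbolic, and $y=x+ta$ is singular for some $t\notin\R$. This forces $r\geq2$. We claim that the curve is a limit of focus curves. Since
\[a=(y-y^*)/(t-\bar t),\qquad x=y-ta,\]
any perturbation of $y$ comes from a perturbation of $(x,a)$ in $\fu\times\fu$, and we can then conjugate $a$ back into $C$. The semisimple elements whose centralizer has derived algebra $\fm(y)\cong\mathfrak{sl}(2,\C)$ are dense among the singular elements (see \cite{Po}). Let $Y$ be a connected component of this complex manifold; it is preserved by $y\mapsto y^*$. For $y\in Y$, the time $t$ is nodal unless the projection of $y^*$ to $\fm(y)$ has zero determinant. The determinant of the projection of $y'$ to $\fm(y)$ is a holomorphic function of $(y,y')\in Y\times Y$. It is not identically zero, as we see by taking $y,y'\in\fa$ on two different conjugate root hyperplanes. Hence it is non-zero on a dense subset of the maximal totally real submanifold $\{y'=y^*\}$. This proves the claim. The focus curves form a semialgebraic set of codimension at least two, and the complement of such a set in its closure has smaller dimension. This proves (ii).

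For (iii), let $x_0$ be a point of the fiber with a non-real node. The maps $f_t$ are defined on a ball around $x_0$. By Proposition \ref{pro:nodes}(ii), the orbits of $4\Re J$ bound disks in this ball of area $\pm4\Re J$. So $4\Re J$ is a non-zero period on the Liouville tori which pass near $x_0$. As $\cR$ meets a ball around $c$ in a connected set, it is a period on all of that set.
\end{proof}

Next we control the limits of the periods. We work over a compact box in $C\times C$ whose interior contains all the parameters under consideration. \emph{Definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$. We use cell decomposition and the theory of dimension for definable sets \cite{DM}.

\begin{lemma}\label{lem:graph}
There is a compact definable set $\cG\subset\cB\times\R^N$ whose fibers over $\cB$ are finite and non-empty, with the following properties.
\begin{enumerate}[(i)]
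\item If $(c,v)\in\cG$ and $c\in\cR$, then $v$ is the value at $c$ of a basis of periods.
\item If $(c,v)\in\cG$, and $c$ is a focus curve or a corner with a node of negative time, then $v$ lies on a rational linear hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
The zeros of $\cD\circ c$ lie in a fixed annulus $A=\{R^{-1}<|t|<R\}$. Let
\[\Sigma_c=\{(t,\mu)\in\overline A\times\fa^\C\mid\chi(\mu)=c(t)\}.\]
By Lemma \ref{lem:simple}, the set $\cR'\subset\cR$ where these zeros are simple is connected and dense. We continue (\ref{eq:actions}) along paths in $\cR'$. This shows that near each point of $\cR'$ there is a basis of periods consisting of integrals of the forms $\ip{\mu}{\alpha^\vee}\,dt/(4\pi it)$ over loops in $\Sigma_c$.

By Hardt's triviality theorem, $\cR'$ is a finite union of semialgebraic cells over each of which the family $\Sigma_c$ is trivial. On each open cell we thus get a basis of periods $I$ given by integrals over semialgebraic families of loops. It is definable by \cite{CLR}. The loops have uniformly bounded length, so $I$ is bounded. Let $\cG$ be the closure of the union of the graphs of these finitely many maps.

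If $c_k\to c$, then a subsequence of the corresponding loops converges uniformly to a rectifiable loop in $\Sigma_c$, and the integrals converge. The integral of a holomorphic form over a loop in the complex curve $\Sigma_c$ depends only on its homotopy class. So the fiber of $\cG$ over $c$ is countable. Being definable, it is finite.

Finally, a cell meets a small ball around $c$ in finitely many components. On each of them, a single-valued period is a fixed integer combination of the components of $I$. This gives (i). Together with Lemma \ref{lem:strata}(iii) and (\ref{eq:vanishing}), it gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lift}]
By Lemma \ref{lem:strata}(ii) there is a proper algebraic subset $\Theta$ outside of which the fibers of $p:Z'\to C\times C$ have dimension at most $N-3$. We consider the map
\[\Gamma:[1,s_1]\times[0,1]\to C\times C,\qquad\Gamma(s,u)=(s\lambda^u,a^u).\]
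For (i) we take $s_1=1$. For (ii) we take any integer $s_1>1$, and we assume that (i) has been proved. We pull back $\cB$, $\cR$ and $\cG$ by $\Gamma$, without changing their names.

Let $Z\subset\cB$ be the complement of $\cR$ and of the set of corners all of whose nodes have positive time. By Proposition \ref{pro:corner} it is compact. For $T\subset\cB$, write $\cG(T)\subset\R^N$ for the union of the fibers of $\cG$ over $T$.

We claim that $\cG(Z)$ is a null set. By Lemma \ref{lem:graph}(ii) we only need to consider $\cG(Z')$. The fibers of $\cG$ are finite, so it is enough to see that the pullback of $Z'$ has dimension at most $N-1$. For $s_1=1$ this follows from Lemma \ref{lem:strata}(i). In the other case the segment meets $\Theta$ in finitely many points. So the part of $Z'$ over the segment has dimension at most $N-2$, and the rescaling adds one dimension. This proves the claim. If $Z_\epsilon$ is the $\epsilon$-neighborhood of $Z$, then by compactness
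\begin{equation}\label{eq:small}
\mathrm{vol}\,\cG(Z_\epsilon)\to0\qquad\text{as }\epsilon\to0.
\end{equation}

For almost every $c\in\cR_{p_0}$ the edge $u=0$ has an isoperiodic lift. This is trivial if $s_1=1$, and it follows from (i) otherwise. Let $\mathcal{E}$ be the set of those $c$ for which this lift does not extend to the whole domain of $\Gamma$. For $c\in\mathcal{E}$ there is a largest $u_c\in(0,1]$ such that it extends to $[1,s_1]\times[0,u_c)$. Let $\Gamma_c\subset\cR$ be the graph of this extension. It leaves every compact subset of $\cR$, so it accumulates at some point $z\in\cB\setminus\cR$ with $u=u_c$.

We show that $z\in Z$. Otherwise, in the chart of Proposition \ref{pro:corner} at $z$, the set $\cR$ is given by inequalities $I_l<s\lambda^u_{i_l}$, all of which are equalities at $z$. Take a point of $\Gamma_c$ very close to $z$ and decrease $u$. The $I_l$ stay constant, while the right hand sides decrease at a fixed positive rate. So the lift leaves $\cR$ after a very short time, which contradicts the definition of $\Gamma_c$.

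Thus $\Gamma_c$ meets $Z_\epsilon$ for every $\epsilon>0$. For $v\in\R^N$ put
\[S_v=\{b\in\cR\mid(b,v)\in\cG\}.\]
For each $c\in\mathcal{E}$ there is $v(c)\in\cG(Z_\epsilon)$ such that $\Gamma_c$ meets $S_{v(c)}$. Fix a piecewise analytic basis of periods $I$ on $\cR_{p_0}$. By Lemma \ref{lem:graph}(i) we have $v(c)=gI(c)$ with $g\in\mathrm{GL}(N,\Z)$. We take the first $g$ which works in some enumeration of this group. Then $c\mapsto v(c)$ is measurable, and it preserves volume on each of countably many pieces of $\mathcal{E}$.

Finally we bound the multiplicity of this map. We apply cell decomposition to the definable family $S_v$, listing first the coordinates $v$ and then $u$. This gives a number $Q$, independent of $v$ and $\epsilon$, such that each $S_v$ is a union of at most $Q$ cells, and each cell meets every set $\{u<u'\}$ in a connected set. The periods are locally constant on a cell, because they take countably many values there. Hence, if $\Gamma_c$ meets a cell, then it contains the whole part of the cell where $u<u_c$. It follows that two graphs $\Gamma_c$ and $\Gamma_{c'}$ which meet the same cell intersect. By uniqueness of lifts, $c=c'$.

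So $c\mapsto v(c)$ is at most $Q$-to-one, and $\mathrm{vol}\,\mathcal{E}\leq Q\,\mathrm{vol}\,\cG(Z_\epsilon)$. By (\ref{eq:small}), the set $\mathcal{E}$ is null.
\end{proof}

\begin{thebibliography}{HKRW}

\bibitem[AHLL]{AHLL} A. Alekseev, B. Hoffman, J. Lane and Y. Li, \emph{Action-angle coordinates on coadjoint orbits and multiplicity free spaces from partial tropicalization}, Adv. Math. 414 (2023).

\bibitem[ANXZ]{ANXZ} A. Alekseev, A. Neitzke, X. Xu and Y. Zhou, \emph{WKB asymptotics of Stokes matrices, spectral curves and rhombus inequalities}, Comm. Math. Phys. 405 (2024).

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky, \emph{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. 143 (2001).

\bibitem[BO]{BO} A. Bolsinov and A. Oshemkov, \emph{Bi-Hamiltonian structures and singularities of integrable systems}, Regul. Chaotic Dyn. 14 (2009).

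\bibitem[Br]{Br} Yu. Brailov, \emph{Geometry of translations of invariants on semisimple Lie algebras}, Sb. Math. 194 (2003).

\bibitem[CLR]{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).

\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem[El]{El} L. H. Eliasson, \emph{Normal forms for Hamiltonian systems with Poisson commuting integrals: elliptic case}, Comment. Math. Helv. 65 (1990).

\bibitem[FFR]{FFR} B. Feigin, E. Frenkel and L. Rybnikov, \emph{Opers with irregular singularity and spectra of the shift of argument subalgebra}, Duke Math. J. 155 (2010).

\bibitem[Ga]{Ga} F. R. Gantmacher, \emph{The theory of matrices}, Vol. 2, Chelsea, 1959.

\bibitem[GrS]{GrS} P. Grinevich and M. Schmidt, \emph{Period preserving nonisospectral flows and the moduli space of periodic solutions of soliton equations}, Phys. D 87 (1995).

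\bibitem[GS]{GS} V. Guillemin and S. Sternberg, \emph{The Gelfand--Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. 52 (1983).

\bibitem[HKRW]{HKRW} I. Halacheva, J. Kamnitzer, L. Rybnikov and A. Weekes, \emph{Crystals and monodromy of Bethe vectors}, Duke Math. J. 169 (2020).

\bibitem[HK]{HK} M. Harada and K. Kaveh, \emph{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. 202 (2015).

\bibitem[HV]{HV} J. W. Helton and V. Vinnikov, \emph{Linear matrix inequality representation of sets}, Comm. Pure Appl. Math. 60 (2007).

\bibitem[HL]{HL} B. Hoffman and J. Lane, \emph{Stratified gradient Hamiltonian vector fields and collective integrable systems}, arXiv:2008.13656.

\bibitem[KLM]{KLM} M. Kapovich, B. Leeb and J. Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. 81 (2009).

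\bibitem[Ka]{Ka} M. Kashiwara, \emph{Similarity of crystal bases}, Contemp. Math. 194 (1996).

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[LPR]{LPR} A. Lewis, P. Parrilo and M. Ramana, \emph{The Lax conjecture is true}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[LP]{LP} A. Leykin and D. Plaumann, \emph{Determinantal representations of hyperbolic curves via polynomial homotopy continuation}, Math. Comp. 86 (2017).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. 3 (1990).

\bibitem[MT]{MT} D. Mart\'inez Torres, \emph{Canonical domains for coadjoint orbits}, arXiv:2001.02623.

\bibitem[MZ]{MZ} E. Miranda and N. T. Zung, \emph{Equivariant normal form for nondegenerate singular orbits of integrable Hamiltonian systems}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

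\bibitem[MF]{MF} A. Mishchenko and A. Fomenko, \emph{Euler equations on finite-dimensional Lie groups}, Math. USSR Izv. 12 (1978).

\bibitem[Nu]{Nu} W. Nuij, \emph{A note on hyperbolic polynomials}, Math. Scand. 23 (1968).

\bibitem[Po]{Po} V. L. Popov, \emph{Irregular and singular loci of commuting varieties}, Transform. Groups 13 (2008).

\bibitem[RS]{RS} A. Reyman and M. Semenov-Tian-Shansky, \emph{Reduction of Hamiltonian systems, affine Lie algebras and Lax equations}, Invent. Math. 54 (1979).

\bibitem[Sp]{Sp} D. Speyer, \emph{Horn's problem, Vinnikov curves, and the hive cone}, Duke Math. J. 127 (2005).

\end{thebibliography}

\end{document}
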